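\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Decomposition into cylindrical cells]{A singly exponential decomposition\\ into cylindrical cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cylindrical algebraic decomposition (CAD) of $\R^n$ may need a number of cells
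doubly exponential in $n$, whichever projection operator is used.
Several recent methods keep the cylindrical shape of each cell but relax the way
in which the cells fit together. The bounds known for them are still doubly exponential.
We prove that, for any family of polynomials whose degrees sum to $d$, the space $\R^n$
is a disjoint union of at most $n^{O(n^2)}d^n$ cylindrical cells in each of which every
polynomial has constant Lazard valuation, and hence constant sign.
The exponent of $d$ is optimal, the coordinates are not changed, and the cells can be
computed in singly exponential time. The cells are bounded by continuous
semialgebraic functions, which for unbounded cells may take infinite values.
The proof replaces projection by a descent through critical loci inside $\R^n$,
along which all degrees remain linear in $d$.
\end{abstract}

\maketitle

\section{Introduction}

A {\em cylindrical algebraic decomposition (CAD)}, as defined by Collins \cite{Collins},
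has two features. Each cell is {\em cylindrical}: it is described by bounds on $x_1$,
then bounds on $x_2$ in terms of $x_1$, and so on. The cells are also
{\em cylindrically arranged}: their projections to each $\R^i$ are equal or disjoint.
The first feature makes it easy to sample a cell, to project it, or to integrate over it.
The second allows one to eliminate alternating quantifiers.

Lazard's method \cite{Lazard}, whose validity was proved by McCallum, Parusi\'nski and
Paunescu \cite{MPP}, constructs a CAD for any input, in the given coordinates, from a small
projection set. Work on projection continues \cite{BM, MBM}. But no projection operator can
avoid a doubly exponential number of cells, by the lower bounds of Davenport and
Heintz \cite{DH} and of Brown and Davenport \cite{BD}.

This has led to methods which use cylindrical cells without building a CAD, such as
NLSAT \cite{JdM}, non-uniform CAD \cite{Brown} and cylindrical algebraic
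coverings \cite{ADEK}; see \cite{DEWCAD} for an overview.
Brown \cite[Section 6]{Brown} observed that the known lower bounds do not apply once the
cylindrical arrangement is dropped. He raised the possibility of a CAD-style method for
satisfiability and existential quantifier elimination whose complexity is
comparable to that of the singly exponential algorithms \cite{GV, BPR}.
So far, however, the worst case bounds for all these methods remain doubly exponential
\cite{BES}.

Two earlier results come close. The vertical decomposition of Chazelle, Edelsbrunner, Guibas
and Sharir \cite{CEGS}, see also \cite{Koltun, AES}, partitions $\R^n$, $n\ge4$, into
$O(s^{2n-4+\varepsilon})$ cylindrical cells for $s$ polynomials of fixed degree. It still
eliminates one variable at a time, so its bounds for the degrees and for the implied constant are
doubly exponential in $n$. Basu, Pollack and Roy \cite{BPR08} cover a closed and bounded
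semialgebraic set by singly exponentially many contractible sets, but these are neither disjoint
nor cylindrical.

In this paper we show that cylindrical cells alone do not force doubly exponential growth.
If the degrees of the input polynomials sum to $d$, then $\R^n$ can be partitioned,
in the given coordinates, into $n^{O(n^2)}d^n$ valuation-invariant cylindrical cells, and
this can be done in singly exponential time. For fixed $n$ this is the order of magnitude of the classical
bound for the number of connected regions cut out by the polynomials \cite{Warren}.
To our knowledge, no singly exponential bound was known even for a covering by cylindrical cells.
Our cells have continuous rather than analytic boundaries; Remark \ref{remcells} gives
the exact comparison with the usual definitions.

Section 2 states the results and outlines the method. Section 3 shows how to split an algebraic set
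into smooth pieces with only linear growth of degrees. Section 4 proves the
staircase theorem, which plays the part that delineability plays for CAD.
The main theorems are proved in Section 5. The appendix derives a degree bound used in
Section 3 from the Nadel vanishing theorem.

\section{Cylindrical cells and the main results}

\begin{defn}[Cylindrical cell]\label{defcell}
The one-point space $\R^0$ is a cylindrical cell. A \emph{cylindrical cell} in $\R^i$ is
a section or a sector over a cylindrical cell $S\subset\R^{i-1}$. A \emph{section} is the graph of a
continuous semialgebraic function $S\to\R$. A \emph{sector} is a set
\[
\{(x,x_i)\in S\times\R:\ \theta^-(x)<x_i<\theta^+(x)\},
\]
where $\theta^-<\theta^+$ are continuous semialgebraic functions $S\to[-\infty,+\infty]$.
\end{defn}

A cylindrical cell is homeomorphic to an open cube, and its projection to each $\R^j$ is again a
cylindrical cell.

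\begin{rem}\label{remcells}
For bounded cells this is exactly the standard notion \cite[Chapter 5]{BPR}. For unbounded cells it
is a little wider, since a bound may be infinite on only part of $S$.
The cells of a Lazard CAD have the further property that each bound is a single analytic root function.
Our bounds will be root functions only piecewise. The lower bounds of \cite{DH, BD} are unaffected
by these differences, because they rest on the cylindrical arrangement and the connectedness of
the cells.
\end{rem}

Recall from \cite{Lazard, MPP} that the \emph{Lazard valuation} of a nonzero polynomial $f$ at a point
is the lexicographically least $\mathbf v\in\N^n$ for which $\partial^{\mathbf v}f$ does not
vanish there. If it is constant on a set, $f$ is \emph{valuation-invariant} in that set. In a connected
subset of $\R^n$ this implies that $f$ has constant sign.

Throughout, $n\ge2$, and $A$ is a finite set of nonzero polynomials in $K[x_1,\dots,x_n]$, where $K$ is
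a subfield of $\R$. The sum of their total degrees is at most $d$, with $d\ge1$, and
\[
D=(33n^3)^{n+1}d .
\]

\begin{thm}\label{mainthm}
There is a partition of $\R^n$ into at most
\[
\binom{D+n}{n}\le n^{O(n^2)}d^n
\]
cylindrical cells, in each of which every element of $A$ is valuation-invariant.

Moreover, let $V\subset\C^n$ be the common zero set of some elements of $A$. If $V$ has dimension $k$
and the degrees of its irreducible components sum to $\Delta$, then $V\cap\R^n$ is the union of at most
$\Delta\binom{D+k}{k}$ of these cells.
\end{thm}

\begin{thm}\label{algthm}
Suppose that the coefficients of the elements of $A$ are integers of at most $B$ bits. Then such a
partition can be computed with $B^{O(1)}(2d)^{n^{O(1)}}$ bit operations. Each cell, its projections,
and the graphs of its bounds are given by quantifier-free formulas whose lengths and degrees are
at most $(2d)^{n^{O(1)}}$, with coefficients of at most $B(2d)^{n^{O(1)}}$ bits.
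\end{thm}

\begin{rem}
The hyperplanes $x_i=j$, with $1\le i\le n$ and $1\le j\le d/n$, cut $\R^n$ into at least $(d/n)^n$
open regions. So the first bound of Theorem \ref{mainthm} is optimal up to a factor depending only
on $n$. The second bound shows how equational constraints lower the exponent.
\end{rem}

\begin{cor}
Let $S\subset\R^n$ be defined by a Boolean combination of sign conditions on $A$.
\begin{enumerate}
\item $S$ is a disjoint union of at most $n^{O(n^2)}d^n$ cylindrical cells. If $S$ is bounded, these
are cells in the standard sense.
\item The projection of $S$ to any $\R^j$ is a union of at most that many cylindrical cells.
They are obtained by discarding the bounds on $x_{j+1},\dots,x_n$.
\item The integral over $S$ of an integrable function is a sum of at most that many iterated
integrals, in the given order of the variables, with continuous limits.
\end{enumerate}
\end{cor}

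The corollary is immediate from Theorem \ref{mainthm}. We now outline the proof of the theorem.
The degrees in a CAD grow because a discriminant or resultant records events at different points of a
fibre in one polynomial, and the next projection compares all pairs of such events. We avoid this by
staying in $\R^n$. A smooth piece $X$ of dimension $k$ is a union of curves, called leaves, along
which its last free coordinate varies. We choose a function $r$ on $X$ which tends to $0$ at both ends of
every leaf. The local extrema of $r$ along the leaves form a subset of $X$ of dimension less than $k$,
defined by polynomials whose degree is larger only by a factor $O(n^3)$.
We decompose this subset recursively. We then give each local maximum an open interval
of its leaf, and each local minimum a point of its leaf, so that the leaf is partitioned.
The staircase theorem does this continuously, although other extrema appear and disappear and the
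leaves break apart. Each cell of extrema then yields exactly one cell of $X$.
The new bounds have high degree, but they are never fed back into the recursion.

\section{Lists of polynomials and regular pieces}

In this section all polynomials have coefficients in $K$ unless we say otherwise, $Z(\cdot)$ denotes
the zero set in $\C^n$, and ``component'' means irreducible component over $K$.
For $Y\subset\C^n$ we put $Y(\R)=Y\cap\R^n$.

\begin{defn}[List]
A \emph{list} of degree at most $e$ is a finite sequence $h_1,h_2,\dots$ of polynomials of degree
at most $e$. The \emph{stratum} of the entry $h_i$ is
\[
Y_i=Z(h_1,\dots,h_{i-1})\setminus Z(h_i).
\]
To \emph{refine} the entry $h_i$ by $a_1,\dots,a_s$ is to insert $h_ia_1,\dots,h_ia_s$
immediately before $h_i$.
\end{defn}

The strata are disjoint, and each entry vanishes on all later strata. Refinement splits $Y_i$ into the sets
\begin{equation}\label{split}
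Y_i\cap Z(a_1,\dots,a_{j-1})\setminus Z(a_j)\quad(1\le j\le s),\qquad Y_i\cap Z(a_1,\dots,a_s),
\end{equation}
and it leaves the other strata unchanged.

\begin{exmp}\label{lazardlist}
Put $q=1+x_1^2+\dots+x_n^2$, and let $f\ne0$ have degree at most $d$. List the polynomials
$q\,\partial^{\mathbf v}f$, $|\mathbf v|\le d$, in the lexicographic order of $\mathbf v$.
This list has degree at most $d+2$. The real parts of its strata partition $\R^n$
according to the Lazard valuation of $f$.
\end{exmp}

We need two facts about the components of an algebraic set. In both, the point is that the degree bound
is linear in the degree of the equations.

\begin{lem}\label{equations}
Let $F\subset\C^n$ be the zero set of polynomials of degree at most $e$. Let $\W$ be a nonempty
set of components of $F$, all of codimension $c\ge1$. Let $\mathcal G$ be a basis of the space of
polynomials of degree at most $ce$ which vanish on all members of $\W$. Then there are $W\in\W$ and
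$g_1,\dots,g_c\in\mathcal G$ whose differentials are independent on a dense open subset of $W$.
\end{lem}

This is a routine application of multiplier ideals, and its proof is in the appendix.
The next lemma uses the classical Bezoutian determinant.

\begin{lem}\label{separation}
Let $g=(g_1,\dots,g_c)$ have degrees at most $N$. Let $W$ be a component of $Z(g)$ on a
dense open subset of which $dg_1,\dots,dg_c$ are independent. Then some polynomial $b$ of degree at most
$cN$ vanishes on $Z(g)\setminus W$ but not identically on $W$.
\end{lem}

\begin{proof}
The closure of $Z(g)\setminus W$ is defined over $K$, so it suffices to find $b$ with
complex coefficients. Take generic linear coordinates $(x',x'')\in\C^{n-c}\times\C^c$.
Then $W$ is finite over $\C^{n-c}$, we have $|x''|=O(1+|x'|)$ on $W$, and
$\det(\partial g/\partial x'')\ne0$ at a general point of $W$. Write
\begin{equation}\label{bezout}
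g(x',x'')-g(x',y)=\Gamma(x',x'',y)\,(x''-y),
\end{equation}
where $\Gamma$ is a $c\times c$ matrix of polynomials of degree less than $N$.
If $(x',x'')$ and $(x',y)$ are distinct points of $Z(g)$ then $\det\Gamma=0$. If $y=x''$ then
$\Gamma=\partial g/\partial x''$. For general $x'$ put
\[
b(x',x'')=\sum_{(x',y)\in W}\det\Gamma(x',x'',y).
\]
This function is holomorphic outside a hypersurface and is $O((1+|x|)^{cN})$. By the theorems of
Riemann and Liouville it extends to a polynomial of degree at most $cN$.
By continuity the formula holds for every $x'$, provided the points of $W$ are counted with suitable
multiplicities. Hence $b=0$ on $Z(g)\setminus W$, while $b=\det(\partial g/\partial x'')\neq0$ at a
general point of $W$.
\end{proof}

\begin{defn}[Regular piece]\label{defpiece}
A \emph{regular piece} of dimension $k$ is a nonempty set $X=Z(g_1,\dots,g_{n-k})\setminus Z(H)$, together
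with a set $I\subset\{1,\dots,n\}$ of size $k$, which satisfies the following conditions.
\begin{enumerate}
\item The determinant $J=\det(\partial g_i/\partial x_j)_{j\notin I}$ divides $H$. Thus $X$ is
smooth and the $x_i$, $i\in I$, are local coordinates on it.
\item If $k\ge1$, let $m=\max I$, and let $\xi$ be the vector field $\partial/\partial x_m$ in these local
coordinates. Then $\xi x_j=0$ for all $j<m$.
\end{enumerate}
The piece has \emph{degree at most} $E$ if $\deg H\le E$ and, when $k\ge1$, the field
$H\xi$ is the restriction of a polynomial vector field $\Theta$ with coefficients of degree at most $E$.
\end{defn}

\begin{prop}\label{pieces}
Let $Y=F\setminus Z(h)$ have dimension at most $k$, where $h$ and the equations of $F$ have degree at
most $e$. There are $a_1,\dots,a_s$, of degree at most $2n^2e$, such that each set into which they
split $Y$ as in \eqref{split} either has dimension less than $k$, or is a regular piece of dimension $k$
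and degree at most $3n^2e$. In the second case $\deg g_i\le ne$ for all $i$, and $H=ha_j$ for the corresponding $j$.
\end{prop}

\begin{proof}
If $\dim Y<k$ there is nothing to do. If $\dim Y=k=n$ then $F=\C^n$, and we take $s=1$, $a_1=1$.
So let $c=n-k\ge1$, and let $\W$ be the set of $k$-dimensional components of $F$ which meet $Y$.

We build the sequence in steps, deleting one member of $\W$ at each step. Let $Y'$ be the part of $Y$
where all the polynomials chosen so far vanish. We maintain two properties: $Y'$ contains $Y\cap W$ for all
$W\in\W$, and $Y'\setminus\bigcup\W$ has dimension less than $k$.

While $\W\ne\emptyset$, take $\mathcal G$, $W$ and $g$ from Lemma \ref{equations}. Then $W$ is a
component of $Z(g)$, and we take $b$ from Lemma \ref{separation}. Let $I$ be the set of $i$ such that $x_i$ is
transcendental over $K(x_1,\dots,x_{i-1})$ in the function field $K(W)$. These $x_i$ form a transcendence basis,
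so the determinant $J$ does not vanish identically on $W$. Append to the sequence the elements of
$\mathcal G$, and then $bJ$. All these have degree at most $2c^2e$.

The sets split off by the elements of $\mathcal G$ lie in $Y'\setminus\bigcup\W$, so they have dimension
less than $k$. The set $X$ split off by $bJ$ satisfies
\[
W\setminus Z(hbJ)\subset X\subset Z(g)\setminus Z(hbJ)\subset W\setminus Z(hbJ),
\]
the last inclusion by the choice of $b$. So $X=Z(g)\setminus Z(H)$ with $H=hbJ$, and $X$ is dense in $W$.
If $k\geq1$ and $j<m$, then $x_j$ is algebraic over $K(x_i:i\in I\setminus\{m\})$, whence $\xi x_j=0$.
By Cramer's rule the nonzero coefficients of $J\xi$ are, up to sign, $c\times c$ minors of the Jacobian matrix of $g$.
Thus $X$ is a regular piece of degree at most $e+2c^2e\le3n^2e$.

Now delete $W$ from $\W$. The other members of $\W$ lie in the closure of $Z(g)\setminus W$, so $b$
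vanishes on them. Also $\dim (W\cap Z(bJ))<k$. Hence both properties persist.
When $\W$ is empty, the remainder $Y'$ has dimension less than $k$.
\end{proof}

\section{The staircase theorem}

Let $U\subset\R^n$ be semialgebraic, let $l\ge0$, and let
\[
(v,t):U\to(-1,1)^l\times(-1,1)
\]
be a semialgebraic local homeomorphism. A \emph{leaf} is a connected component of a fibre of $v$.
Each fibre has finitely many leaves, and $t$ maps each leaf homeomorphically onto an open interval, its
\emph{range}. We write $y<z$ if $y$ and $z$ lie on the same leaf and $t(y)<t(z)$. This relation is
semialgebraic, by Hardt's triviality theorem \cite[Section 9.3]{BCR} or by the proof of Lemma \ref{sameleaf} below.
The \emph{segment} $[y,z]$ of a leaf has \emph{length} $t(z)-t(y)$. For $\zeta$ in the range of the leaf of $y$,
we write $y\langle\zeta\rangle$ for the point of that leaf where $t=\zeta$.

A local homeomorphism which is injective on a compact subset of $U$ is injective near that subset.
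So every segment has an open neighbourhood, which we call a \emph{box}, that $(v,t)$ maps homeomorphically
onto the product of a ball and an interval. In particular $y\langle\zeta\rangle$ is continuous in $(y,\zeta)$.
If $v_i\to v(y)$, a box lets us move any point or segment of the leaf of $y$ to the fibre over $v_i$, for large $i$,
keeping $t$ fixed. We call the result its \emph{translate}. Note that the leaves containing the translates may
be much longer than the leaf of $y$.

Let $r:U\to(0,1]$ be a continuous semialgebraic function such that:
\begin{enumerate}
\item[(R1)] $r$ is not constant on any segment of positive length;
\item[(R2)] $r$ tends to $0$ at both ends of every leaf;
\item[(R3)] for every $\ell>0$ there is $\kappa>0$ such that every segment of length $\ell$ contains a point where $r\ge\kappa$.
\end{enumerate}
Local maxima and minima of $r$ are always taken along the leaves. Let $M\subset U$ be the set of local
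maxima. By (R1), $r$ is piecewise strictly monotone on each leaf, with finitely many local extrema.
By (R2), every leaf meets $M$.

\begin{thm}[Staircase theorem]\label{staircase}
There is a continuous semialgebraic function $\theta:U\setminus M\to[-1,1]$ with the following property.
Let $L$ be a leaf with range $(a,b)$ and with $p$ local maxima. Then $\theta$ is constant on each of the
$p+1$ components of $L\setminus M$, and its values there, from left to right, satisfy
\[
a=\theta_0<\theta_1<\dots<\theta_p=b .
\]
\end{thm}

One would like to take for $\theta_1,\dots,\theta_{p-1}$ the values of $t$ at the local minima. This choice is
discontinuous whenever a new pair of extrema is born. The new maximum has to start with a step of height zero.
On the other hand, when a leaf breaks at a deep minimum, the value of $\theta$ there has to approach the break.
We meet both requirements by formulas which involve maxima and only $l+1$ summands.
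A sum over all the local maxima of a leaf could have doubly exponential degree.

\subsection{Continuous minorants}
The dominance argument in the next proof is the one behind the evaluators of \cite[Section 5.1]{MPP}.

\begin{lem}\label{minorants}
Let $\eta:(-1,1)^l\to(0,1]$ be semialgebraic, but not necessarily continuous. There are continuous
semialgebraic functions $\varepsilon_0,\dots,\varepsilon_l\ge0$ such that for every $v$ some $j$ satisfies
$0<\varepsilon_j(v)\le\eta(v)$.
\end{lem}

\begin{proof}
We may assume $l\ge1$. Describe the graph of $\eta$ by a quantifier-free formula in $(v,T)$. For each $v$,
the number $\eta(v)$ is a root of a polynomial $\sum_ic_i(v)T^i$ of this formula which is not identically zero
in $T$. Since $0<\eta(v)\le1$, the lowest nonzero coefficient has absolute value at most $\eta(v)\sum_i|c_i(v)|$.
Dividing all the coefficients by a large constant, we obtain finitely many polynomials $P_i(v)$, of degree at most $N\geq 1$
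say, such that for every $v\in(-1,1)^l$ some $i$ satisfies $0<|P_i(v)|\le\eta(v)$.

Put $\nu=((l+1)N)^l+1$. Any $l+1$ of these polynomials, repetitions allowed, satisfy a nontrivial relation
$\Phi(P_{i_0},\dots,P_{i_l})=0$ of degree less than $\nu$ in each argument. Indeed, the $\nu^{l+1}$ monomials
in question lie in a space of dimension at most $((l+1)N\nu)^l<\nu^{l+1}$. Fix one relation for each tuple.
Choose $c\in(0,1)$ so that each nonzero coefficient of each $\Phi$ exceeds, in absolute value, $c$ times the sum
of the absolute values of all the coefficients of $\Phi$. We claim that values $T_j=P_{i_j}(v)$ cannot satisfy
\begin{equation}\label{chain}
0<|T_0|<c,\qquad 0<|T_j|<c\,|T_{j-1}|^{l\nu}\quad(1\le j\le l).
\end{equation}
Let $T^\alpha$ be the least monomial of $\Phi$ in the lexicographic order which compares the exponents of
$T_l$ first. If $T^\beta$ is another of its monomials, and $j$ is the largest index with $\beta_j\ne\alpha_j$, then
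\eqref{chain} gives $|T^\beta/T^\alpha|\le|T_j|\prod_{i<j}|T_i|^{-\nu}<c$. Hence $\Phi(T)\ne0$, which proves the claim.

Write $u_+=\max\{u,0\}$, and define
\[
\varepsilon_0=c,\qquad
\varepsilon_{j+1}=c\,\Bigl(\max_i\,\min\{|P_i|,\ \varepsilon_j-|P_i|\}\Bigr)_+^{\,l\nu}.
\]
Suppose that $\varepsilon_j(v)>\eta(v)$. Then the maximum is positive at $v$, and an index $i_j$ attaining it satisfies
$0<|P_{i_j}(v)|<\varepsilon_j(v)$ and $0<\varepsilon_{j+1}(v)\le c|P_{i_j}(v)|^{l\nu}$.
If the conclusion failed at $v$, this would apply in turn to $j=0,\dots,l$, and would produce \eqref{chain}.
\end{proof}

\subsection{The weight of a local maximum}
For $y\le z$ put
\begin{align*}
\up(y,z)&=\max\{r(s')-r(s):\ y\le s\le s'\le z\},\\
\dn(y,z)&=\max\{r(s)-r(s'):\ y\le s\le s'\le z\},
\end{align*}
and let $\mu(y,z)=\mu(z,y)$ be the minimum of $r$ on $[y,z]$. These three functions are continuous in any box.
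Call $\lambda\in[0,r(y)]$ \emph{admissible} for $y$ if
\begin{equation}\label{admissible}
\begin{aligned}
\up(z,y)&\ge\lambda\dn(z,y)&&\text{whenever } z<y \text{ and } \mu(z,y)>r(y)-\lambda,\\
\dn(y,z)&\ge\lambda\up(y,z)&&\text{whenever } z>y \text{ and } \mu(y,z)>r(y)-\lambda .
\end{aligned}
\end{equation}
The admissible numbers form an interval containing $0$. Its supremum is the \emph{weight} $w(y)$.
Observe that
\begin{equation}\label{top}
r\le r(y)\text{ on }[z,y]\ \Longrightarrow\ \up(z,y)\ge r(y)-\mu(z,y)\ge\dn(z,y),
\end{equation}
and symmetrically to the right of $y$. Since $\lambda\le1$, such a point $z$ always satisfies the
inequality in \eqref{admissible}.

\begin{lem}\label{weights}
The weight has the following properties.
\begin{enumerate}
\item $w(y)>0$ if and only if $y\in M$.
\item $w$ is upper semicontinuous on $U$.
\item If $y\in M$ and $v_i\to v(y)$, then for large $i$ there are $y_i\in M$ with $v(y_i)=v_i$, such that
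$y_i\to y$ and $w(y_i)\to w(y)$.
\item If $r(s)\ge\kappa>0$, then the leaf of $s$ contains $y\in M$ with $w(y)\ge\kappa/2$ and $\mu(s,y)\ge\kappa/2$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we treat only the first line of \eqref{admissible}.

(1) If $y\notin M$, then $r$ decreases just before $y$ or increases just after $y$. In the first case, points $z<y$ near
$y$ have $\up(z,y)=0<\dn(z,y)$ and $\mu(z,y)=r(y)$, so no $\lambda>0$ is admissible. If $y\in M$, choose $y^-<y$ with
$r$ increasing on $[y^-,y]$. For $z$ in this segment, $\dn(z,y)=0$. For $z<y^-$ we have
$\up(z,y)\ge r(y)-r(y^-)>0$ and $\dn(z,y)\le1$. So all small $\lambda$ are admissible.

(2) Let $y_i\to y$, and let $\lambda$ be admissible for all $y_i$. Then $\lambda\le r(y)$. If $z<y$ and
$\mu(z,y)>r(y)-\lambda$, the same strict inequalities hold for $y_i$ and the translates $z_i$, for large $i$.
So $\up(z_i,y_i)\ge\lambda\dn(z_i,y_i)$. Passing to the limit, we see that $\lambda$ is admissible for $y$.

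(3) Choose $y^-<y<y^+$ with $r$ increasing on $[y^-,y]$ and decreasing on $[y,y^+]$. Let $y_i$ maximize $r$ on the translate
$[y^-_i,y^+_i]$. Then $y_i\to y$, so $y_i\in M$ for large $i$. Fix $0<\lambda<\lambda'<w(y)$. In view of (2), it is enough to
show that $\lambda$ is admissible for $y_i$ when $i$ is large.

By (R2) there is a last point $z^-<y$ at which $r=r(y)-(\lambda+\lambda')/2$. For large $i$ its translate satisfies
$0<r(z_i^-)<r(y_i)-\lambda$, so only the points of $[z_i^-,y_i]$ need be tested.
Those in $[y_i^-,y_i]$ are covered by \eqref{top}. If $z^-\le z\le y^-$, then the admissibility of $\lambda'$ for $y$ gives
\[
\up(z,y)-\lambda\dn(z,y)\ge(1-\lambda/\lambda')\up(z,y)\ge(1-\lambda/\lambda')(r(y)-r(y^-)).
\]
This lower bound is positive and independent of $z$. By uniform continuity in a box, the required inequality
therefore holds on all of $[z_i^-,y_i^-]$ for large $i$.

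(4) Let $y$ maximize $r$ on the component of $\{r>\kappa/2\}$, in the leaf, which contains $s$. It exists by (R2), and
$r(y)\ge\kappa$. For $\lambda=\kappa/2$, all the points to be tested lie in this component, so \eqref{top} applies.
\end{proof}

\subsection{Proof of Theorem \ref{staircase}}
Let $\eta(v)$ be the least of the following finitely many positive numbers: $1$, the weights of the local maxima over $v$,
and the values of $r$ at the local extrema over $v$. Take $\varepsilon_0,\dots,\varepsilon_l$ from Lemma \ref{minorants}.
For $s$ and $y$ on one leaf put $\sigma(s,y)=\min\{w(y),\mu(s,y)\}$.

Let $z\in U\setminus M$ lie on the leaf $L$, with range $(a,b)$, and let $v=v(z)$. For $s\in L$ define
\begin{align*}
G^-(s,z)&=\sum_{j=0}^l\ \max_{y\in M,\ y<z}\ (2+t(y))\min\{\varepsilon_j(v),\sigma(s,y)\},\\
G^+(s,z)&=\max_{y\in M,\ y>z}\ \sigma(s,y),
\end{align*}
where an empty maximum is $0$. For $\zeta\in[a,b]$ define
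\[
\alpha_z(\zeta)=\sup_{s\in L}\,(t(s)-\zeta)_+\,G^-(s,z),\qquad
\beta_z(\zeta)=\sup_{s\in L}\,(\zeta-t(s))_+\,G^+(s,z).
\]
The functions $G^\pm(\cdot,z)$ are continuous, and they tend to $0$ at the ends of $L$ because $\sigma(s,y)\le r(s)$.
So both suprema are attained, and they are continuous in $\zeta$.

If no local maximum precedes $z$, then $\alpha_z=0$. Otherwise $G^-(\cdot,z)>0$, and $\alpha_z$ decreases strictly on $[a,b]$
to $\alpha_z(b)=0$. Likewise $\beta_z=0$ if no local maximum follows $z$, and otherwise $\beta_z$ increases strictly
from $\beta_z(a)=0$. Since $L$ meets $M$, the difference $\alpha_z-\beta_z$ is strictly decreasing and has exactly one zero in $[a,b]$.
We define $\theta(z)$ to be this zero.

The function $\theta$ is semialgebraic, and it is constant on the components of $L\setminus M$. It equals $a$ on the first
component and $b$ on the last, and it lies in $(a,b)$ on the others.

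\emph{Step 1: the values increase strictly.}
Let $z<z'$ be separated by a local maximum. Choose $j$ with $0<\varepsilon_j(v)\le\eta(v)$. For $y\in M\cap L$, the minimum
$\mu(s,y)$ is attained at $s$ or at a local extremum. By the definition of $\eta$ it follows that
\[
\min\{\varepsilon_j(v),\sigma(s,y)\}=\min\{\varepsilon_j(v),r(s)\},
\]
which is positive and independent of $y$. Because of the factor $2+t(y)$, the $j$th summand of $G^-(s,z')$ therefore
strictly exceeds that of $G^-(s,z)$, for every $s$. The other summands do not decrease. As the suprema are attained,
$\alpha_{z'}>\alpha_z$ on $[a,b)$. Also $\beta_{z'}\le\beta_z$ and $\theta(z)<b$. Hence
$\alpha_{z'}-\beta_{z'}$ is positive at $\theta(z)$, and $\theta(z')>\theta(z)$.

It remains to prove continuity. Let $z_i\to z$ in $U\setminus M$, and let $L_i$ be the leaf of $z_i$.
For large $i$, the translate over $v(z_i)$ of any given segment of $L$ lies in $L_i$.

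\emph{Step 2: if $\zeta\in(a,b)$, then $\alpha_{z_i}(\zeta)\to\alpha_z(\zeta)$ and $\beta_{z_i}(\zeta)\to\beta_z(\zeta)$.}
We treat $\alpha$, the argument for $\beta$ being the same. Given $\kappa>0$, choose a segment
$\Sigma=[c^-,c^+]\subset L$ with $r(c^\pm)<\kappa$, whose interior contains $z$, $z\langle\zeta\rangle$ and $M\cap L$.
Let $\Sigma_i=[c_i^-,c_i^+]$ be its translate. A pair $(s,y)$ which contributes to $\alpha_{z_i}(\zeta)$ has
$s>c_i^-$ and $y<c_i^+$. If $s$ or $y$ lies outside $\Sigma_i$, then one of $c_i^\pm$ lies between them, so
$\sigma(s,y)<\kappa$ for large $i$. Thus restricting $s$ and $y$ to $\Sigma_i$ changes $\alpha_{z_i}(\zeta)$ by at most
$6(l+1)\kappa$. The same holds for $\alpha_z(\zeta)$ and $\Sigma$.

It now suffices to show that the restricted suprema converge. Since $\Sigma$ is compact, this will follow if each
restricted maximum in $G^-(s_i,z_i)$ converges to the corresponding maximum in $G^-(s,z)$ whenever $s_i\in\Sigma_i$ tends to $s\in\Sigma$.
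The lower limit is large enough by Lemma \ref{weights}(3). For the upper limit, pass to a subsequence along which maximizers
$y_i$ converge to some $y\in[c^-,z]$, and apply Lemma \ref{weights}(2). Either $w(y)=0$, or $y\in M$. In the second case $y<z$, because
$z\notin M$. In both cases the upper limit is at most the maximum in $G^-(s,z)$.

\emph{Step 3: $\limsup\theta(z_i)\le\theta(z)$.}
Suppose first that $\theta(z)<b$, and let $\theta(z)<\zeta<b$. Then $\alpha_z(\zeta)<\beta_z(\zeta)$. By Step 2 the same holds for
$z_i$, so $\theta(z_i)<\zeta$ for large $i$.

Now let $\theta(z)=b$, and suppose that $\theta(z_i)>\zeta:=b+3\ell$ along a subsequence, for some $\ell>0$.
Then the range of $L_i$ contains $[b,\zeta]$, and $\alpha_{z_i}(\zeta)>\beta_{z_i}(\zeta)$.
By (R2), $L$ has points $c^+>z$ where $r$ is arbitrarily small. For large $i$, the translate of such a point separates $z_i$ from all
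$s\in L_i$ with $t(s)>b$. Therefore
\begin{equation}\label{valley}
\sup\{\sigma(s,y):\ s,y\in L_i,\ t(s)>b,\ y<z_i\}\longrightarrow0 .
\end{equation}
In particular $\alpha_{z_i}(\zeta)\to0$. On the other hand, (R3) gives $\kappa>0$ and points $s_i\in L_i$ with
$b+\ell\le t(s_i)\le b+2\ell$ and $r(s_i)\ge\kappa$. Lemma \ref{weights}(4) gives $y_i\in M\cap L_i$ with
$\sigma(s_i,y_i)\ge\kappa/2$. By \eqref{valley}, $y_i>z_i$ for large $i$. So $\beta_{z_i}(\zeta)\ge\ell\kappa/2$, a contradiction.

\emph{Step 4: $\liminf\theta(z_i)\ge\theta(z)$.}
This is the mirror image of Step 3. In the case $\theta(z)=a$, with $\zeta=a-3\ell$, we obtain $\beta_{z_i}(\zeta)\to0$ and
$\alpha_{z_i}(\zeta)\ge\ell\min\{\varepsilon_j(v(z_i)),\kappa/2\}$ for every $j$. Choosing $j$ with $\varepsilon_j(v)>0$, we reach the same
contradiction.
\qed

\section{Proof of the main results}

\subsection{A function on a regular piece}\label{function}
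Let $X=Z(g)\setminus Z(H)$ be a regular piece of dimension $k\ge1$ and degree at most $E$, with $I$, $m$, $\xi$ and $\Theta$ as
in Definition \ref{defpiece}. Suppose that $E\ge n+3$ is an integer, and that $q=1+\sum x_i^2$ divides $H$.
Let $\chi(x)=x/\sqrt{1+x^2}$, regarded as a homeomorphism $[-\infty,+\infty]\to[-1,1]$. Put
\[
U=X(\R),\qquad v=(\chi(x_i))_{i\in I\setminus\{m\}},\qquad t=\chi(x_m).
\]
This is the situation of Section 4, with $l=k-1$. The leaves are the integral curves of $\xi$, and $x_1,\dots,x_{m-1}$ are constant on them.

We need a function $r$ satisfying (R1)--(R3). The obvious candidate, a normalization of $|H|$, may fail (R3). The cause is the one which produces
nullified polynomials in CAD: since the coordinates are fixed, $H$ may vanish on a whole curve of a fibre.

\begin{exmp}
Take $g=x_3^2-x_2^2-x_1$, $I=\{1,2\}$ and, ignoring the factor $q$, $H=x_3(x_3-x_2)$. Over $x_1=0$, the half-line
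$x_3=-x_2>0$ is a leaf which ends at the origin. For small $x_1>0$, the leaf $x_3=(x_2^2+x_1)^{1/2}$ passes near the origin and goes
on along the deleted line $x_3=x_2$. There $H$ stays small, and $\xi H=-(x_3-x_2)^2/x_3$ has no zero to mark the break.
The logarithmic derivative $\xi H/H=-(x_3-x_2)/x_3^2$ does detect the break. As $x_1\to0$ it blows up at $x_2=0$, but it tends to $0$ for each fixed $x_2>0$.
\end{exmp}

The next lemma shows that logarithmic derivatives always behave in this way.

\begin{lem}\label{logder}
For every $N\ge1$ there is $C_N$ with the following property. Let $\varphi$ be a nowhere vanishing $C^1$ function on an interval of length $\ell$,
with $P(t,\varphi(t))=0$ for some nonzero polynomial $P$ of degree at most $N$. Then $|\varphi'/\varphi|\le C_N/\ell$ at some point.
\end{lem}

\begin{proof}
Rescale so that $\ell=1$, and write $P=\sum a_i(t)T^i$, keeping only the nonzero $a_i$. Together these have at most $N(N+1)$ complex roots.
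So there is a subinterval of length $c=c(N)>0$ at distance at least $c$ from all the roots, and on it $|a_i'/a_i|\le N/c$.
Suppose that $|\varphi'/\varphi|>C>2N/c$ throughout. For $i\ne j$, the function $\log|a_i\varphi^i/a_j\varphi^j|$ then has derivative
of absolute value at least $C-2N/c$ on the subinterval. So it lies in $[-\log N,\log N]$ on a set of length at most $2\log N/(C-2N/c)$.
But the terms $a_i\varphi^i$ sum to zero, so at every point the two largest in absolute value differ by a factor of at most $N$. Hence
$c\le 2(N+1)^2\log N/(C-2N/c)$, and this bounds $C$.
\end{proof}

Put $\rho=H/q^E$ and
\begin{equation}\label{defR}
R=u(x_m)+(1+x_m^2)^3\Bigl(\frac{\xi\rho}{\rho}\Bigr)^2,\qquad u(T)=T^{2n+2}+\sum_{i=0}^{n+1}u_iT^i .
\end{equation}
This is a regular function on the complex set $X$. For $x\in X$, the equations $\xi^jR(x)=0$, $1\le j\le n+1$, form a triangular linear
system which determines $u_1,\dots,u_{n+1}$ as regular functions of $x$. The vectors so obtained form a constructible subset of $\C^{n+1}$ of dimension at most $n$.
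Choose an integer vector outside it, and then an integer $u_0$ such that $u\ge1$ on $\R$. Then $X$ is the disjoint union of the sets
\[
X_j=\{x\in X:\ \xi R=\dots=\xi^{j-1}R=0,\ \xi^jR\ne0\},\qquad1\le j\le n+1 .
\]

\begin{prop}\label{critical}
The function $r=1/R$ on $U$ satisfies {\rm(R1)--(R3)}. For $j\ge2$ we have $\dim X_j<k$. Moreover
$\xi^jR=P_j/H^{4+2j}$, where $P_j$ is a polynomial of degree at most $(6+2j)E$.
\end{prop}

\begin{proof}
If $\xi R$ vanished on a segment of positive length, or on a nonempty open subset of $X$, then all the $\xi^jR$, $j\geq 1$, would vanish there.
This proves (R1) and the statement on dimensions. Along a leaf we have $dx_m/dt=(1+x_m^2)^{3/2}$, so
\[
R=u(x_m)+\Bigl(\frac{d}{dt}\log|\rho|\Bigr)^2\ge1 .
\]
As $t$ tends to an end $b$ of the range, the point of the leaf either goes to infinity or converges. A limit point lies in $Z(g)$ but not
in $U$, so it is a zero of $H$. In both cases $\rho\to0$. The Puiseux expansion of $\rho$ therefore begins with a positive power of $|t-b|$, and so
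$R\to\infty$. This is (R2).

The image of $U$ under $(v,t,\rho)$ is semialgebraic, and its fibres over $v$ have dimension at most $1$. Fix a quantifier-free description of it.
Each fibre lies in the zero set of the product of those polynomials of the description which do not vanish identically for that $v$. So Lemma \ref{logder}
applies to $\rho$ on all leaves with one value of $N$. Given a segment of length $\ell$, apply the lemma to its middle third. There $|t|\le1-\ell/3$, so
$u(x_m)$ is bounded in terms of $\ell$. This gives (R3).

Finally, $\xi\rho/\rho=(\Theta H-E(H/q)\Theta q)/H^2$, and the numerator has degree at most $2E$. So $R=P_0/H^4$ with
$\deg P_0\le4E+2n+6\le6E$. The formula $\xi(P/H^i)=(H\,\Theta P-iP\,\Theta H)/H^{i+2}$ gives the remaining bounds.
\end{proof}

\subsection{Lifting the cells}
Keep this notation, and let $\theta$ be given by Theorem \ref{staircase}. The local extrema of $r$ are the real points of the sets $X_j$
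with $j$ even. To each of them we attach a subset $\Lambda(y)$ of its leaf. For a local minimum $y$, put
\[
\Lambda(y)=\{y\langle\theta(y)\rangle\}.
\]
For a local maximum $y$, let $\theta^-(y)<\theta^+(y)$ be the values of $\theta$ just before and just after $y$, and put
\[
\Lambda(y)=\{y\langle\zeta\rangle:\ \theta^-(y)<\zeta<\theta^+(y)\}.
\]
On each leaf the maxima and minima alternate, beginning and ending with a maximum. Hence, by Theorem \ref{staircase},
the sets $\Lambda(y)$ partition $U$.

\begin{prop}\label{lifting}
Let $j$ be even, and let $C\subset X_j(\R)$ be a cylindrical cell. Then $\Lambda(C)=\bigcup_{y\in C}\Lambda(y)$ is a cylindrical cell.
It lies in the same connected component of $U$ as $C$.
\end{prop}

\begin{proof}
The sign of $\xi^jR$ is constant on $C$, so $C$ consists only of maxima or only of minima. There are finitely many extrema with given
$x_1,\dots,x_{m-1}$. Hence the last $n-m+1$ steps in the construction of $C$ are sections, and
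$C=\{y(x'):x'\in S\}$, where $S\subset\R^{m-1}$ is a cylindrical cell and $y$ is continuous.

Suppose that $C$ consists of minima. Then the projection of $\Lambda(C)$ to $\R^m$ is the section $x_m=\chi^{-1}(\theta(y(x')))$ over $S$.

Suppose that $C$ consists of maxima. We check that $\theta^\pm$ are continuous on $C$. Let $y_0\in C$, and take a box around $y_0$ in which $\xi^jR$ has no zero.
If $y\in C$ lies in this box, then Taylor's formula for $\xi R$ at $y$ shows that $y$ is the only critical point of $r$ in the box over $v(y)$.
So $\theta^\pm(y)=\theta(y\langle t(y_0)\pm\ell\rangle)$ for a fixed small $\ell$ and all $y\in C$ near $y_0$, and this is continuous in $y$.
Thus the projection of $\Lambda(C)$ to $\R^m$ is the sector over $S$ with bounds $\chi^{-1}(\theta^\pm(y(x')))$.

In both cases the only point of $\Lambda(C)$ over $(x',x_m)$ is $y(x')\langle\chi(x_m)\rangle$, which depends continuously and semialgebraically on
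$(x',x_m)$. So $\Lambda(C)$ is obtained from its projection to $\R^m$ by taking $n-m$ sections. The last assertion holds because $C$ and the leaves are connected.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}\label{mainproof}
Let $f$ be the product of the elements of $A$, and put $e_k=3d\,(33n^3)^{n-k}$. We construct lists $\LL_n,\dots,\LL_0$, each obtained
from the previous one by refinements. The list $\LL_k$ will have degree at most $e_k$, and some of its strata, all of dimension at most $k$, will be declared \emph{active}.

Let $\LL_n$ be the list of Example \ref{lazardlist}, with all its strata active. Every entry of every later list is then divisible by $q$.
Given $\LL_k$ with $k\ge1$, we proceed in two stages.
\begin{enumerate}
\item Refine the entry of each active stratum by Proposition \ref{pieces}. The resulting strata of dimension less than $k$ are active in $\LL_{k-1}$.
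The other resulting strata are regular pieces $X$ of degree at most $E=3n^2e_k$, each having its polynomial $H$ as entry.
\item Refine the entry of each such $X$ by the polynomials $P_1,\dots,P_{n+1}$ of Proposition \ref{critical}. This splits $X$ into the sets $X_j$.
Those with $j$ even are active in $\LL_{k-1}$.
\end{enumerate}
No other strata are active. The new entries have degree at most $(2n+9)E\le33n^3e_k=e_{k-1}$, as required.

Finally, apply stage (1) to $\LL_0$. This splits its active strata into regular pieces of dimension $0$. Let $Q$ be the finite set of
real points of these pieces. For every $k$, the set $Q$ is contained in the union of the active strata of $\LL_k$.

\emph{The cells.} We claim that, for each active stratum $Y$ of $\LL_k$, the set $Y(\R)$ has a partition into cylindrical cells indexed by $Q\cap Y$,
in which each cell lies in the same connected component of $Y(\R)$ as its index. For $k=0$, the cells are the points themselves.
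For $k\ge1$, the set $Y$ is a disjoint union of active strata of $\LL_{k-1}$, to which induction applies, and of regular pieces $X$. For such a piece,
$Q\cap X$ is the union of the sets $Q\cap X_j$ with $j$ even. By induction these points index a partition of the set of local extrema into cells $C$.
By Proposition \ref{lifting}, the cells $\Lambda(C)$ form the required partition of $X(\R)$.

For $k=n$ we obtain a partition of $\R^n$ indexed by $Q$. Each cell lies, together with its index, in a connected set in which $f$ is valuation-invariant.
If a product is valuation-invariant in a connected set, then so is each factor \cite[Proposition 3.4]{MPP}. So every element of $A$ is
valuation-invariant in each cell. Moreover, a cell lies in $V$ if its index does, and it is disjoint from $V$ otherwise.

\emph{The count.} We use a triangularity argument like that of R\'onyai, Babai and Ganapathy \cite{RBG}.
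Let $y\in Q$ lie in the zero-dimensional piece $Z(g_1,\dots,g_n)\setminus Z(H)$. With $\Gamma$ as in \eqref{bezout} for $c=n$, put
\[
\phi_y(x)=H(x)\det\Gamma(x,y).
\]
This real polynomial has degree at most $3n^2e_0+n^2e_0\le D$. It is nonzero at $y$. It vanishes at the other points of the same piece, because
$\det\Gamma$ does, and on all later strata of the final list, because $H$ does. If $Q$ is ordered by strata, the matrix $(\phi_y(y'))_{y,y'\in Q}$ is
therefore triangular with nonzero diagonal. So the $\phi_y$ are linearly independent, and $|Q|\le\binom{D+n}{n}$.

For the same reason, the $\phi_y$ with $y\in Q\cap V$ are linearly independent as functions on $V$. By Chardin's bound for the Hilbert function \cite{Chardin},
the restrictions of the polynomials of degree at most $D$ to an irreducible variety of dimension $k'$ and degree $\Delta'$ form a space of dimension at most
$\Delta'\binom{D+k'}{k'}$. Summing over the components of $V$, we get $|Q\cap V|\le\Delta\binom{D+k}{k}$.
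\qed

\subsection{Proof of Theorem \ref{algthm}}
Now $K=\Q$. Call a number \emph{small} if it is at most $(2d)^{n^{O(1)}}$. Thus $D$ is small, and so is a small number raised to a power $n^{O(1)}$.
Call a formula \emph{small} if it has $n^{O(1)}$ variables, its length and degrees are small, and its coefficients have at most $B$ times a small number of bits.
A \emph{small description} is a small quantifier-free formula. \emph{Quickly} means in time $B^{O(1)}$ times a small number.
We use two known tools.
\begin{enumerate}
\item[(T1)] A small formula with a bounded number of quantifier blocks can be converted quickly into a small description. The polynomials of a small
formula have a small number of realizable sign conditions, and these can be listed quickly \cite[Chapters 13 and 14]{BPR}.
\item[(T2)] Given a small number of polynomials in $x_1,\dots,x_n$, of small degree and with coefficients of $B'$ bits, the components over $\Q$ of their zero set can be computed in time
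$B'^{\,O(1)}$ times a small number. Each component comes with a generic point. This is a presentation of its function field as a simple extension of a field of rational functions, together with
expressions for the $x_i$. The degrees in these data are small, and the coefficients have at most $B'$ times a small number of bits \cite{Chistov, Grigoriev}; see also \cite{GV}.
\end{enumerate}

\emph{The lists.} By substituting generic points, one can test whether a polynomial vanishes on a component. By linear algebra one can also find a basis of the polynomials of a given small
degree which vanish on given components. This yields $\mathcal G$ in Proposition \ref{pieces}. We find $W$ and $g$ by trying all possibilities, and $I$ is the
lexicographically first index set whose determinant $J$ is nonzero on $W$. We find $b$ in a basis of the polynomials of degree at most $c^2e$ which vanish on the other components of $Z(g)$.

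The real vectors $(u_1,\dots,u_{n+1})$ to be avoided in \eqref{defR} form a set with empty interior. We eliminate the real and imaginary parts of $x$ from its definition by (T1). The set then lies in
the zero set of a nonzero polynomial of small degree, so a search of a small integer grid finds a suitable vector. With $S=\sum_{i\ge1}|u_i|$ we may take $u_0=1+S+S^2$.

In Proposition \ref{pieces}, the polynomials of each step are computed from the components of $F$, and not from the polynomials of earlier steps. Hence the passage from $\LL_k$ to $\LL_{k-1}$ multiplies
the number of entries, and the length of the coefficients, by a small factor. This factor is independent of $k$, since all degrees are at most $D$. There are $n+1$ rounds. So all the lists and regular pieces have
small descriptions and are computed quickly.

\begin{lem}\label{sameleaf}
For each regular piece of positive dimension in this construction, a small description of the relation $y<z$ on $U$ can be computed quickly.
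\end{lem}

\begin{proof}
We use Thom's lemma \cite[Section 2.5]{BCR}: if a family of polynomials in one variable is closed under differentiation, then each sign condition on it defines a point, an open interval or the empty set.

For each $i$, the image of $U$ under $(v,t,x_i)$ has finite fibres over $(v,t)$. Compute a small description of this image, and close its polynomials under $\partial/\partial x_i$.
By Thom's lemma, distinct points of a fibre have distinct sign vectors. Splitting $U$ by the signs of all these polynomials, for all $i$, we write $U$ as a union of a small number of
graphs of partial maps $\varphi(v,t)$.

For each $\varphi$, compute small descriptions of its domain and of the set of $(v,t)$ such that $\varphi(v,\cdot)$ is continuous at $t$. Close their polynomials under $\partial/\partial t$, and
split the graph by their signs. The map $\varphi(v,\cdot)$ has only finitely many discontinuities. Hence each resulting set $U_\alpha$ meets each fibre of $v$ in a connected or empty set $U_{\alpha,v}$.

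For given $v$, join $\alpha$ and $\beta$ by an edge if one of $U_{\alpha,v}$, $U_{\beta,v}$ meets the closure of the other. Two points over $v$ lie on the same leaf exactly when their indices lie in the same component
of this graph. By (T1), the presence of each edge has a small description in terms of $v$. List the realizable sign conditions of all the polynomials in these descriptions. For each of them the graph is constant, and we compute its components.
The relation $y<z$ is then a small Boolean combination of these sign conditions, of the conditions $y\in U_\alpha$ and $z\in U_\beta$, and of $v(y)=v(z)$ and $t(y)<t(z)$.
\end{proof}

\emph{The cells.} Fix a regular piece $X$ of positive dimension. Starting from $r$ and the relation $<$, we defined in turn $M$, $\up$, $\dn$, $\mu$, $w$ and $\eta$. Each definition is a formula with $O(n)$ variables and a bounded number of
quantifier blocks, so (T1) gives small descriptions of all of them. In Lemma \ref{minorants} the number of tuples and the exponent $l\nu$ are then small, and the relations $\Phi$ are found by linear algebra.
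So $c$ can be taken rational, with at most $B$ times a small number of bits. The graph of $(\varepsilon_0,\dots,\varepsilon_l)$ is the conjunction of $l+1$ small quantifier-free conditions.
Next come $G^\pm$, $\alpha$, $\beta$, $\theta$, $\theta^\pm$ and the relation $x\in\Lambda(y)$, which we now write $x\in\Lambda_X(y)$. Again each definition has $O(n)$ variables and a bounded number of blocks. Here we use that $G^-$ has only $l+1\le n$ summands.
The number of successive applications of (T1) is an absolute constant. So the relation $x\in\Lambda_X(y)$ has a small description, which is computed quickly from $X$ and $R$ alone.

Each point $p\in Q$ has a small description, by Thom's lemma as above. Let $X^1\supset\dots\supset X^j$, with $j\le n$, be the regular pieces of positive dimension in the construction which contain $p$.
By Subsection \ref{mainproof}, the cell with index $p$ is the set of all $y_0\in\R^n$ such that
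\[
\exists y_1\cdots\exists y_j\ \Bigl(y_j=p\ \wedge\ \bigwedge_{i=1}^j\ y_{i-1}\in\Lambda_{X^i}(y_i)\Bigr).
\]
This is a small formula with one block of at most $n^2$ quantified variables. One application of (T1) gives a small description of the cell. A bounded number of further applications give its projections and the graphs of its bounds.
\qed

\section{Conclusion}

We have shown that $\R^n$ can be partitioned into $n^{O(n^2)}d^n$ valuation-invariant cylindrical cells in singly exponential time. Like Lazard's method, the construction applies to any
input in any system of coordinates. Together with \cite{DH, BD}, this shows that the doubly exponential size of CAD is due to the cylindrical arrangement of the cells and not to their shape.

The result concerns asymptotic complexity. Our algorithm calls on singly exponential quantifier elimination, and we do not claim that it is practical. Its output does not have the tree structure of a non-uniform CAD in the sense
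of \cite{Brown}, and it gives no bound for the running time of existing solvers. It would be useful to know whether the descent through critical loci can be used to build a single cell around a sample point, as those solvers require.

Three geometric questions remain. We do not know whether a singly exponential partition exists with analytic bounds. Nor do we know whether, for unbounded sets in the given coordinates, every bound can be made either finite everywhere or infinite everywhere.
Finally, the factor $n^{O(n^2)}$ comes from the growth of degrees over $n$ rounds, and we have no reason to think that it is necessary.

\section{Appendix. Proof of Lemma \ref{equations}}

The use of vanishing theorems to obtain degree bounds linear in $e$ is well known; see \cite{BEL, Lazarsfeld}. We recall what we need from \cite[Sections 1.8, 9.2 and 9.4]{Lazarsfeld}.

Let $\mathfrak a\ne0$ be an ideal sheaf on $\mathbb P^n$, and fix a log resolution of $\mathfrak a$. For a prime divisor $E$ on the resolution, let $a_E=\ord_E\mathfrak a$, and let $k_E\ge0$ be the
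coefficient of $E$ in the relative canonical divisor. For rational $\lambda>0$, the multiplier ideal $\mathcal J=\mathcal J(\mathfrak a^\lambda)$ consists locally of the functions $\varphi$ such that
\begin{equation}\label{multiplier}
\ord_E\varphi\ge\lfloor\lambda a_E\rfloor-k_E\qquad\text{for all }E .
\end{equation}
If $\mathfrak a(e)$ is globally generated, the Nadel vanishing theorem gives $H^i(\mathbb P^n,\mathcal J(j))=0$ for $i>0$ and $j+n+1>\lambda e$.
By Mumford's theorem, $\mathcal J(N)$ is globally generated if $H^i(\mathbb P^n,\mathcal J(N-i))=0$ for all $i>0$. Hence $\mathcal J(N)$ is globally generated for every integer $N\ge\lambda e$.

\begin{proof}[Proof of Lemma \ref{equations}]
Let $\mathfrak a$ be generated by the equations of $F$, homogenized to degree $e$. Let $W'$ range over the complex irreducible components of the members of $\W$, and put
\[
\lambda(W')=\min\{(k_E+1)/a_E:\ E\text{ maps onto the closure of }W'\}.
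\]
We may choose the resolution so that, for each $W'$, it carries the divisor obtained by blowing up the generic point of $W'$. This divisor has $k_E=c-1$ and $a_E\ge1$, so $\lambda(W')\le c$.
Let $\lambda$ be the largest of the numbers $\lambda(W')$, and suppose that it is attained at $W'_0$.

For each $W'$, the right side of \eqref{multiplier} is at least $1$ for some $E$ mapping onto the closure of $W'$. So $\mathcal J$ vanishes on every $W'$.
Since $W_0'$ is an irreducible component of $F$, the only divisors with $a_E>0$ which meet the fibre over a general point of $W'_0$ are those mapping onto the closure of $W_0'$.
For these the right side of \eqref{multiplier} is at most $1$. So near a general point of $W'_0$, the sheaf $\mathcal J$ is the full ideal sheaf of $W_0'$.

Since $\lambda\le c$, the sheaf $\mathcal J(ce)$ is globally generated. Its sections are polynomials of degree at most $ce$ which vanish on all members of $\W$, and their differentials have rank $c$ at a general point of $W_0'$.
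The union of $\W$ is defined over $K$, so these sections are complex linear combinations of the elements of $\mathcal G$. Hence some $g_1,\dots,g_c\in\mathcal G$ have a Jacobian minor of size $c$ which does not vanish identically on $W_0'$.
Let $W\in\W$ contain $W'_0$. The minor has coefficients in $K$, and $W$ is irreducible over $K$, so the minor is nonzero on a dense open subset of $W$.
\end{proof}

\end{document}
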